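\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ui}[1]{{\left|\!\left|\!\left| #1 \right|\!\right|\!\right|}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\crr}{cr}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title[Matrix monotone functions of order two]{Sharp perturbation inequalities for matrix monotone functions of order two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that matrix monotonicity of order two implies, in every dimension, sharp norm inequalities usually derived from operator monotonicity. If $f \geq 0$ is continuous and $2$-monotone on $[0,\infty)$, then $\|f(A)-f(B)\| \leq f(\|A-B\|)$ for all positive operators $A$ and $B$, and the corresponding commutator inequality holds with constant one in every unitarily invariant norm. On arbitrary subsets of the real line, we characterize strictly increasing $2$-monotone functions by a Schwarz--Pick inequality for matrices of all sizes.
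\end{abstract}

\maketitle

\section{Introduction}

Let $F \subset \R$. A function $f : F \to \R$ is called $n$-monotone if $f(A) \leq f(B)$ whenever $A \leq B$ are Hermitian $n \times n$ matrices with spectra in $F$. It is called operator monotone if this holds for every $n$. Loewner \cite{Low} identified the operator monotone functions on an interval with restrictions of Pick functions. For fixed $n$, and on any set, there is a description in terms of divided differences $[x_0,\ldots,x_k]_f$.

\begin{thm}[Hein\"avaara {\cite[Theorem 1.7]{Hei}}]\label{fixed_order}
A function $f : F \to \R$ is $n$-monotone if and only if
\[
[x_0, \ldots, x_{2k-1}]_{f q^2} \geq 0
\]
for all $1 \leq k \leq n$, all distinct $x_0,\ldots,x_{2k-1} \in F$ and all real polynomials $q$ of degree less than $k$.
\end{thm}

An $n$-monotone function need not preserve the order of larger matrices, and the classical sharp estimates that hold in all dimensions assume monotonicity of every order. The model result is the following.

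\begin{thm}[Kittaneh--Kosaki \cite{KK}, Ando \cite{Ando}]\label{ando}
If $f : [0,\infty) \to [0,\infty)$ is continuous and operator monotone, then all positive operators $A$ and $B$ satisfy\footnote{Positive means positive semidefinite, and operators are bounded. We write $\|\cdot\|$ for the operator norm and $\ui{\cdot}$ for a unitarily invariant norm.}
\[
\|f(A) - f(B)\| \leq f(\|A - B\|).
\]
\end{thm}

Concavity of $f$ is not enough for such inequalities; see Audenaert and Aujla \cite{AA}, and Aleksandrov and Peller \cite{AP} for the estimates that remain. Even for operator monotone $f$, the version for commutators $AX - XB$ is harder. For $f(x) = \sqrt{x}$ it is a conjecture recorded by Pedersen \cite{Ped} (see also \cite{LV}). Bhatia and Kittaneh \cite{BK} obtained it with an extra factor $5/4$. Herrera \cite{Her} lowered the factor to $1.01975$, in the form \eqref{main_ineq} below, whose conjectured constant is $1$.

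Our main result is that all of this holds, with constant one, already at order two.

\begin{thm}\label{main}
Let $f : [0,\infty) \to [0,\infty)$ be continuous. Suppose that $f$ is $2$-monotone or, more generally, that $f$ is concave and has a convex derivative on $(0,\infty)$. Then for every $n$, all $n \times n$ matrices $A, B \geq 0$ and $X \neq 0$, and every unitarily invariant norm,
\begin{equation}\label{main_ineq}
\ui{f(A) X - X f(B)} \leq \ui{X}\, f\!\left(\frac{\ui{AX - XB}}{\ui{X}}\right).
\end{equation}
\end{thm}

\begin{cor}\label{operators}
Let $f$ be as in Theorem \ref{main}. If $A$ and $B$ are positive operators on a Hilbert space and $\|X\| \leq 1$, then
\[
\|f(A) X - X f(B)\| \leq f(\|AX - XB\|).
\]
In particular, the conclusion of Theorem \ref{ando} holds for $f$.
\end{cor}

When $f(0) = 0$, equality holds for $A = cI$, $B = 0$ and $X = I$. The order two cannot be lowered, even for concave functions and at the cost of a constant (Remark \ref{sharp_order}).

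The operator monotone case of Theorem \ref{main} contains the conjectures above, but the theorem covers many more functions, and for these it appears to be new even when $X = I$. They need not have a second derivative at every point. They also include all Bernstein functions. For example, for $A, B \geq 0$ and $\|X\| \leq 1$ we get
\[
\|e^{-A} X - X e^{-B}\| \leq 1 - e^{-\|AX - XB\|}.
\]
Ando's paper also contains a majorization, with $\ui{f(|A-B|)}$ on the right-hand side. We do not prove that form for $2$-monotone functions, nor its commutator analogue from \cite{BK}. For the full class of Theorem \ref{main} it is false (Remark \ref{majorization}).

Our second result says that order two is exactly the order needed for another inequality in all dimensions. For $a < b$ put $\phi_{a,b}(x) = (x-a)/(b-x)$. For Hermitian matrices with spectra in $(a,b)$ let
\[
D_{a,b}(A,B) = \log\left(\phi_{a,b}(B)^{-1/2}\, \phi_{a,b}(A)\, \phi_{a,b}(B)^{-1/2}\right).
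\]
Then $\|D_{a,b}(A,B)\|$ is Thompson's metric \cite{Tho}, transported to the matrix interval $aI < A < bI$. For scalars it is the hyperbolic metric of $(a,b)$.

\begin{thm}\label{schwarz}
Let $F \subset \R$ and let $f : F \to \R$ be strictly increasing. Then the following are equivalent.
\begin{enumerate}
\item $f$ is $2$-monotone.
\item For all $a < b$ in $F$, every $n$, and all Hermitian $n \times n$ matrices $A$ and $B$ with spectra in $F \cap (a,b)$,
\[
\|D_{f(a),f(b)}(f(A),f(B))\| \leq \|D_{a,b}(A,B)\|.
\]
\item The inequality in (2) holds for $n = 1$.
\end{enumerate}
\end{thm}

The equivalence of (1) and (3) is a form of Loewner's determinant condition, so the content lies in (2). A $2$-monotone function on a general set need not extend to one on an interval \cite[Section 7]{Hei}, and our proof does not leave $F$.

Both theorems are proved by reducing to truncated quadratic functions and factorizing their divided differences explicitly. The proof of Theorem \ref{main} starts from an idea of Pedersen, developed by Loring and Vides \cite{LV} and by Herrera \cite{Her}: write $f$ as a bounded function plus an operator Lipschitz function, and estimate the two commutators separately. We split the kernel $f(x) - f(y)$ instead, into parts that do not come from functions of one variable. This extra freedom gives the exact constant.

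\section{Preliminaries}

A kernel on a set $E$ is a real function on $E \times E$. Kernels are multiplied pointwise. For functions $u, v$ on $E$ we write
\[
(u \otimes v)(x,y) = u(x) v(y), \qquad u^{\otimes 2} = u \otimes u, \qquad u \odot v = u \otimes v + v \otimes u.
\]
If $E$ is the disjoint union of $L$ and $R$, then $K^{\times}$ denotes the kernel that equals $K$ on $L \times R$ and $R \times L$ and vanishes elsewhere.

\begin{defn}
Let $K$ be a kernel on $E$ and $W : E \to [0,\infty)$. We write $K \lhd W$ if on every finite subset of $E$ there are maps $\xi, \eta$ into a Euclidean space with
\[
K(x,y) = \langle \xi(x), \eta(y) \rangle, \qquad |\xi(x)|^2 \leq W(x), \qquad |\eta(x)|^2 \leq W(x).
\]
\end{defn}

\begin{lem}\label{rules}
\begin{enumerate}[(i)]
\item If $E$ is finite, the pairs $(K,W)$ with $K \lhd W$ form a closed convex cone. In particular, such relations may be added, on any set $E$.
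\item If $K \lhd W$, then $\pm u^{\otimes 2} K \lhd u^2 W$. In particular $\pm u^{\otimes 2} \lhd u^2$.
\item $u \otimes v - v \otimes u \lhd u^2 + v^2$.
\item If $0 \leq h \leq M$ for a constant $M$, then $h(x) - h(y) \lhd M$.
\item If $K$ is a positive kernel on $L \cup R$ and $t > 0$, then $\pm K^{\times} \lhd W$, where $W(x) = t K(x,x)$ on $L$ and $W(x) = K(x,x)/t$ on $R$.
\end{enumerate}
\end{lem}
\begin{proof}
The relation $K \lhd W$ says that there is a positive matrix $\left(\begin{smallmatrix} P & K \\ K^T & P' \end{smallmatrix}\right)$ in which the diagonals of $P$ and $P'$ are at most $W$. The entries of this matrix are bounded by $\max W$, and (i) follows.

Part (ii) is clear. For (iii) take $\xi = (u,v)$ and $\eta = (v,-u)$. For (iv), with $M > 0$, apply (iii) to $u = h/\sqrt{M}$ and $v = (M-h)/\sqrt{M}$.

For (v) write $K(x,y) = \langle e(x), e(y) \rangle$. Take $\xi = (\sqrt{t}\, e, 0)$ and $\eta = \pm(0, \sqrt{t}\, e)$ on $L$, and $\xi = (0, e/\sqrt{t})$ and $\eta = \pm(e/\sqrt{t}, 0)$ on $R$.
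\end{proof}

If $A = \sum_x x P_x$ and $B = \sum_y y Q_y$ are finite spectral decompositions, put
\[
K(A,B)[X] = \sum_{x,y} K(x,y) P_x X Q_y.
\]
The next lemma is the standard estimate for Schur multipliers.

\begin{lem}\label{schur}
If $K \lhd c$ for a constant $c$, then $\ui{K(A,B)[X]} \leq c \ui{X}$ for all matrices $X$. For the operator norm, this holds on any Hilbert space when $A$ and $B$ have finite spectra.
\end{lem}
\begin{proof}
We have $K(A,B)[X] = \sum_i \xi_i(A) X \eta_i(B)$, where $\sum_i \xi_i(A)^2 \leq cI$ and $\sum_i \eta_i(B)^2 \leq cI$. The Cauchy--Schwarz inequality gives the claim for the operator norm. The adjoint map has the same form, so the claim holds for the trace norm. The $k$th Ky Fan norm of $X$ is the minimum of $\|X_1\|_1 + k\|X_2\|$ over $X = X_1 + X_2$, so it holds for the Ky Fan norms. Ky Fan's dominance theorem finishes the proof; see \cite[Section IV.2]{Bha}.
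\end{proof}

For $\lambda > 0$ consider the truncated quadratic
\[
v_\lambda(x) = \lambda^2 - (\lambda - x)_+^2, \qquad x \geq 0.
\]

\begin{lem}\label{representation}
Let $f : [0,\infty) \to [0,\infty)$ be continuous.
\begin{enumerate}[(i)]
\item If $f$ is $2$-monotone, then $f$ is concave and has a convex derivative on $(0,\infty)$.
\item If $f$ is concave and has a convex derivative on $(0,\infty)$, then there are $s \geq 0$ and a positive measure $\omega$ on $(0,\infty)$ such that, for $x > 0$,
\[
f(x) = f(0) + s x + \int v_\lambda(x)\, d\omega(\lambda), \qquad f'(x) = s + \int v_\lambda'(x)\, d\omega(\lambda).
\]
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) is essentially contained in \cite{Hei}. Theorem \ref{fixed_order} with $q = 1$ shows that the third divided differences of $f$ are non-negative, so $f'$ exists and is convex \cite[Lemma 2.2]{Hei}. Taking $q = \cdot - M$ gives
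\[
0 \leq [x,y,z,M]_{f q^2} = [x,y,z]_{(\cdot) f} - M [x,y,z]_f.
\]
Letting $M \to \infty$ we get $[x,y,z]_f \leq 0$.

Part (ii) is a case of Williamson's representation \cite{Wil}. Since $f$ is concave and non-negative, $f'$ decreases to a limit $s \geq 0$. The right derivative of $f'$ increases to $0$, so it equals $-2\omega((x,\infty))$ for a positive measure $\omega$. Now integrate twice, using Tonelli's theorem.
\end{proof}

\section{Truncated quadratics}\label{quadratic_sec}

This section contains the main step.

\begin{lem}\label{key}
Let $\lambda \geq 2$ and $\eps = \lambda - 1$. There are kernels $K_1 \lhd 1$ and $K_2 \lhd 2\eps$ on $[0,\infty)$ such that
\[
v_\lambda(x) - v_\lambda(y) = K_1(x,y) + (x - y) K_2(x,y).
\]
\end{lem}

Since $v_\lambda(1) - v_\lambda(0) = 1 + 2\eps$, there is no room to spare at the points $0$ and $1$. The construction is arranged so that every error term vanishes at both of them.

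Fix $\lambda \geq 2$. Let $L = [0,\lambda]$, $R = (\lambda,\infty)$ and $d(x) = |x - \lambda|$. We use the constants
\[
\rho = \sqrt{2} - 1, \quad \tau = \sqrt{2} + 1, \quad \theta = 1 - \tfrac{1}{\sqrt{2}}, \quad \kappa = 1 + \tfrac{1}{\sqrt{2}}, \quad m = 2\eps - \tfrac{\rho}{2}
\]
and the polynomial
\[
Q(y) = y^2 + \rho y + 1 = \tau y + (1-y)^2 = (y - \theta)^2 + (y - \theta) + \tfrac{\tau}{2}.
\]
For $x \in R$ put $\alpha = \lambda/x$ and $\beta = \eps/(x-1)$, so that $0 < \beta < \alpha < 1$. Define five functions on $[0,\infty)$ as follows.
\[
\begin{array}{c|ccccc}
 & \chi & r & \nu & p & w \\ \hline
y \in L & 0 & 1 & \lambda - y & y(y-1)/(\lambda\eps) & 1/Q(y) \\
x \in R & \lambda\eps(\alpha - \beta) & \alpha + \chi/\lambda & -\chi & r & \alpha/Q(\lambda)
\end{array}
\]
On $R$ one has
\begin{equation}\label{chi}
\chi = \frac{\lambda \eps d}{x(x-1)} = \lambda\beta(1-\alpha) = \eps\alpha(1-\beta), \qquad d = \frac{\eps(1-\beta)}{\beta}.
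\end{equation}
The kernels of Lemma \ref{key} are
\[
K_1(x,y) = \tau (x-y) w(x) w(y), \qquad K_2(x,y) = [x,y]_{v_\lambda} - \tau w(x) w(y).
\]
They satisfy the required identity, and it remains to bound them.

\begin{lem}\label{first_kernel}
$K_1 \lhd 1$.
\end{lem}
\begin{proof}
We have $K_1 = u_1 \otimes u_2 - u_2 \otimes u_1$ with $u_1 = \tau x w$ and $u_2 = (1-x) w$. By Lemma \ref{rules} (iii) it suffices to show $u_1^2 + u_2^2 \leq 1$. On $L$ this follows from
\[
Q(y)^2 - \tau^2 y^2 - (1-y)^2 = y(1-y)^2 (y + 2\sqrt{2}) \geq 0.
\]
On $R$ we have $u_1^2 + u_2^2 \leq (\tau^2 + 1)\lambda^2/Q(\lambda)^2 < 1$, because $\tau^2 + 1 < 7$ and $Q(\lambda)/\lambda > 2.9$.
\end{proof}

To factorize $K_2$, put
\[
z = \kappa(r - w), \qquad G = \lambda r - \nu - z, \qquad \gamma = G(\lambda), \qquad \mu = 1 - \frac{\kappa w(\lambda)}{\lambda}.
\]
Substituting the definitions gives, on $L$,
\begin{equation}\label{left_formulas}
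z = \frac{\kappa y (y + \rho)}{Q}, \qquad z - 1 = \frac{(y-1)(y + \sqrt{2})}{\sqrt{2}\, Q}, \qquad G = y - z = \frac{y(y-1)(y-\theta)}{Q}.
\end{equation}
In particular $\gamma > 0$. On $R$ we have $w = w(\lambda)(r - \chi/\lambda)$, and hence
\begin{equation}\label{right_formula}
G = \gamma r + \mu \chi \quad \text{on } R.
\end{equation}
Finally, let
\begin{gather*}
g = \frac{m r - G}{\sqrt{m}}, \qquad h = \sqrt{2\rho}\left(z - \frac{r}{2}\right), \qquad k = \frac{G - m\chi/\gamma}{\sqrt{m}}, \\
\Delta = p - \frac{G}{\gamma}, \qquad C = \frac{m - 2\mu\gamma}{\gamma^2}.
\end{gather*}
Let $\Gamma$ and $\Gamma'$ be the symmetric kernels that vanish on $L \times L$ and $R \times R$ and are given for $x \in R$ and $y \in L$ by
\[
\Gamma(x,y) = \chi(x) p(y) \frac{d(y)}{d(x) + d(y)}, \qquad \Gamma'(x,y) = \chi(x) \Delta(y).
\]

\begin{lem}\label{identity}
$K_2 = g^{\otimes 2} - h^{\otimes 2} - k^{\otimes 2} + C \chi^{\otimes 2} + \Gamma' - \Gamma$.
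\end{lem}
\begin{proof}
We first claim that
\begin{equation}\label{step1}
[\cdot,\cdot]_{v_\lambda} = r \odot \nu + \chi \odot p - \Gamma.
\end{equation}
On $L \times L$ both sides equal $2\lambda - x - y$, and on $R \times R$ both vanish. Let $x \in R$ and $y \in L$. Then $[x,y]_{v_\lambda} = (\lambda - y)^2/(x - y)$. The affine function $y \mapsto r(x)(\lambda - y) - \chi(x)$ takes the values $\lambda\alpha$ and $\eps\beta$ at $y = 0$ and $y = 1$, so it interpolates $[x,y]_{v_\lambda}$ at these points. Since $[x,y]_{v_\lambda} - d(x)^2/(x-y)$ is affine in $y$, the interpolation error is
\[
\frac{d(x)^2\, y(y-1)}{x(x-1)(x-y)} = \chi(x) p(y) \frac{d(x)}{d(x) + d(y)} = \chi(x) p(y) - \Gamma(x,y).
\]
This proves \eqref{step1}.

Next we have
\begin{equation}\label{step2}
r \odot \nu - \tau w^{\otimes 2} = g^{\otimes 2} - h^{\otimes 2} - G^{\otimes 2}/m.
\end{equation}
To see this, substitute $\nu = \lambda r - G - z$ and $w = r - z/\kappa$, and use $\tau/\kappa = \sqrt{2}$ and $\tau/\kappa^2 = 2\rho$. Both sides become
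\[
(2\lambda - \tau) r^{\otimes 2} - r \odot G + \rho\, r \odot z - 2\rho\, z^{\otimes 2}.
\]

Expanding $k^{\otimes 2}$ gives
\begin{equation}\label{step3}
\chi \odot p - G^{\otimes 2}/m = -k^{\otimes 2} + (m/\gamma^2) \chi^{\otimes 2} + \chi \odot \Delta.
\end{equation}
By \eqref{right_formula}, $\Delta = -\mu\chi/\gamma$ on $R$, so $\chi \odot \Delta = \Gamma' - (2\mu/\gamma)\chi^{\otimes 2}$. The lemma follows from \eqref{step1}, \eqref{step2} and \eqref{step3}.
\end{proof}

\begin{lem}\label{constants}
We have $m - \gamma = \lambda - \frac12 - \kappa w(\lambda) > 1$ and $0 < C < 6/\lambda$.
\end{lem}
\begin{proof}
Both formulas
\[
m - \gamma = \lambda - \frac12 - \kappa w(\lambda), \qquad \gamma^2 C = \frac{\tau}{2} - \frac{2\kappa w(\lambda) z(\lambda)}{\lambda}
\]
follow from $\gamma = \lambda - z(\lambda)$ and $z(\lambda) = \kappa(1 - w(\lambda))$. As $\kappa w(\lambda) \leq \kappa/Q(2) < 0.3$ and $\sqrt{2} \leq z(\lambda) < \lambda$, we get $m - \gamma > 1$ and $C > 0$.

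We claim that $\gamma^2 C \leq \eps$. If $\lambda \geq 9/4$, this holds because $\tau/2 < 5/4$. If $2 \leq \lambda \leq 9/4$, then $w(\lambda) > 1/7$, so $2\kappa w(\lambda) z(\lambda)/\lambda > 0.3$ and $\gamma^2 C < 1$.

By \eqref{left_formulas}, $\gamma/\eps = (1 - \theta/\lambda)/(1 + \rho/\lambda + 1/\lambda^2)$. This increases with $\lambda$ and equals $2 - \sqrt{2}$ at $\lambda = 2$. Therefore
\[
\lambda C \leq \frac{\lambda}{\eps} \cdot \frac{\eps^2}{\gamma^2} \leq \frac{2}{(2 - \sqrt{2})^2} < 6. \qedhere
\]
\end{proof}

Now $\Gamma' = (u^{\otimes 2})^{\times}$, where $u = \Delta$ on $L$ and $u = \chi$ on $R$. Similarly $\Gamma = (\tilde{u}^{\otimes 2} H)^{\times}$, where $\tilde{u} = p$ on $L$, $\tilde{u} = \chi/d$ on $R$, and
\[
H(x,y) = \int_0^\infty d(x) e^{-s d(x)}\, d(y) e^{-s d(y)}\, ds
\]
is a positive kernel with $H(x,x) = d(x)/2$. Apply Lemma \ref{rules} (v) to $\Gamma'$ with $t = \lambda/2$ and to $\Gamma$ with $t = 2/3$. Together with Lemma \ref{identity} this gives $K_2 \lhd W$, where
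\begin{equation}\label{weight}
W = g^2 + h^2 + k^2 +
\begin{cases}
\frac{\lambda}{2} \Delta^2 + \frac13 p^2 d & \text{on } L, \\[3pt]
\left(C + \frac{2}{\lambda} + \frac{3}{4d}\right) \chi^2 & \text{on } R.
\end{cases}
\end{equation}

\begin{lem}\label{left}
$W \leq 2\eps$ on $L$.
\end{lem}
\begin{proof}
On $L$ we have $r = 1$ and $\chi = 0$, so
\[
g^2 + h^2 + k^2 = 2\eps - 2\left(G - \rho z(z-1) - G^2/m\right).
\]
Put $U = y(y-1)^2/Q^2 \geq 0$ and $S = y^2 + \frac32 \rho y + 2\theta$. By \eqref{left_formulas},
\[
G - \rho z(z-1) = \frac{y(y-1)}{Q^2}\left((y - \theta) Q - \tfrac12 (y + \rho)(y + \sqrt{2})\right) = U S
\]
and $G^2 = U y (y - \theta)^2$.

We claim that $S - y(y-\theta)^2/m \geq \frac25 Q$. We have
\begin{align*}
S - \tfrac25 Q &\geq s_1 := 0.6 y^2 + 0.45 y + 0.18, \\
y(y - \theta)^2 &\leq s_2 := y^3 - 0.58 y^2 + 0.09 y,
\end{align*}
and $m \geq \max(1.79,\, 2y - 2.21)$. So it is enough to check $m s_1 \geq s_2$. For $0 \leq y \leq 2$,
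\[
1.79 s_1 - s_2 \geq (1.654 - y) y^2 + 0.71 y \geq (0.71 - 0.35 y) y \geq 0.
\]
For $y \geq 2$,
\[
(2y - 2.21) s_1 - s_2 \geq 0.2 y^3 + 0.15 y^2 - 0.73 y - 0.4 > 0.
\]
This proves the claim, and hence
\begin{equation}\label{slack}
g^2 + h^2 + k^2 \leq 2\eps - \tfrac45 U Q.
\end{equation}

It remains to bound the other two terms of \eqref{weight}. The last expression for $Q$ gives
\[
(\lambda - \theta) Q(y) - (y - \theta) Q(\lambda) = (\lambda - y)\left(\tfrac{\tau}{2} - (y - \theta)(\lambda - \theta)\right),
\]
and therefore
\[
\Delta = \frac{y(y-1)(\lambda - y)(y_0 - y)}{\lambda \eps Q}, \qquad y_0 = \theta + \frac{\tau}{2(\lambda - \theta)} \in (0,1].
\]
We have $(y_0 - y)^2 \leq \max(1,y^2) \leq Q$, $y(\lambda - y)^2 \leq 4\lambda^3/27$ and $\lambda \leq 2\eps$. Thus
\[
\frac{\lambda}{2} \Delta^2 \leq \frac{2\lambda^2}{27 \eps^2}\, U Q \leq \frac{8}{27}\, U Q.
\]
Also $Q(\lambda)/\eps^2 = 1 + \tau\lambda/\eps^2 \leq 1 + 2\tau < 6$, so
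\[
\frac13 p^2 d = \frac{y(\lambda - y) Q}{3\lambda^2 \eps^2}\, U Q \leq \frac{Q(\lambda)}{12 \eps^2}\, U Q \leq \frac12\, U Q.
\]
Since $\frac{8}{27} + \frac12 < \frac45$, the lemma follows from \eqref{slack}.
\end{proof}

\begin{lem}\label{right}
$W \leq 2\eps$ on $R$.
\end{lem}
\begin{proof}
For $x \geq \lambda$ we have $K_2(x,x) = -\tau w(x)^2$, so Lemma \ref{identity} gives
\begin{equation}\label{diagonal}
h^2 + k^2 = g^2 + \tau w^2 + C \chi^2 \quad \text{on } [\lambda,\infty).
\end{equation}
At $x = \lambda$, this and \eqref{slack} yield $2 g(\lambda)^2 + \tau w(\lambda)^2 \leq 2\eps$.

On $R$, by \eqref{right_formula} and Lemma \ref{constants},
\[
\sqrt{m}\, g = (m - \gamma) r - \mu\chi = (m - \gamma)\alpha - \frac{\chi}{2\lambda}.
\]
Here $0 \leq \chi/\lambda \leq \alpha$ by \eqref{chi}, and $m - \gamma = \sqrt{m}\, g(\lambda) > 1$. Hence $0 \leq g \leq \alpha g(\lambda)$. Since also $w = \alpha w(\lambda)$, we obtain $2g^2 + \tau w^2 \leq 2\eps\alpha^2$. Now \eqref{weight}, \eqref{diagonal} and $C < 6/\lambda$ give
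\[
W \leq 2\eps\alpha^2 + \left(\frac{14}{\lambda} + \frac{3}{4d}\right)\chi^2.
\]
By \eqref{chi}, $\chi^2 = \lambda\eps\, \alpha(1-\alpha)\, \beta(1-\beta)$, and the last term equals
\[
\eps\alpha(1-\alpha)\left(14\beta(1-\beta) + \frac{3\lambda}{4\eps}\beta^2\right).
\]
The bracket is at most $14\beta - \frac{25}{2}\beta^2 < 4$. Therefore $W \leq 2\eps\alpha^2 + 4\eps\alpha(1-\alpha) \leq 2\eps$.
\end{proof}

Lemmas \ref{first_kernel}, \ref{left} and \ref{right} prove Lemma \ref{key}.

\section{General case}

Theorem \ref{main} follows from a statement about kernels alone.

\begin{thm}\label{decomposition}
Let $f$ be as in Theorem \ref{main}, let $c > 0$, and let $E \subset [0,\infty)$ be finite. Then there are kernels
\[
K_1 \lhd f(c) - f(0) - c f'(c), \qquad K_2 \lhd f'(c)
\]
on $E$ such that $f(x) - f(y) = K_1(x,y) + (x-y) K_2(x,y)$.
\end{thm}
\begin{proof}
Replacing $f(x)$ by $f(cx)$ and $E$ by $E/c$, we may assume that $c = 1$. Consider the triples $(\varphi, s_1, s_2) \in \R^E \times \R^2$ for which $\varphi(x) - \varphi(y) = K_1 + (x-y) K_2$ with some $K_1 \lhd s_1$ and $K_2 \lhd s_2$. They form a convex cone. It is closed, by Lemma \ref{rules} (i) and the bounds $|K_i| \leq s_i$. We must show that it contains
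\[
T(f) = \left(f|_E,\; f(1) - f(0) - f'(1),\; f'(1)\right).
\]
This is clear for constants and for $f(x) = x$. Since $T$ is linear, Lemma \ref{representation} reduces the claim to $f = v_\lambda$.

For $\lambda \geq 2$ the claim is Lemma \ref{key}. For the other values, note that by Lemma \ref{rules} (iv) the cone contains $T(u)$ whenever
\begin{equation}\label{bounded}
u(0) = 0, \qquad 0 \leq u \leq u(1), \qquad u'(1) = 0.
\end{equation}
If $\lambda \leq 1$, then $v_\lambda$ itself satisfies \eqref{bounded}.

If $1 < \lambda < 2$, put $u = v_\lambda - (\lambda - 1) v_2$. Then $u'(x) = 2(2-\lambda)(1-x)$ on $[0,\lambda]$ and $u' \leq 0$ on $[\lambda,\infty)$. Moreover $u(0) = 0$ and $u = (2-\lambda)^2$ on $[2,\infty)$. So $u$ satisfies \eqref{bounded}, and $T(v_\lambda) = T(u) + (\lambda - 1) T(v_2)$ lies in the cone.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $AX = XB$, the left-hand side of \eqref{main_ineq} vanishes. Otherwise, apply Theorem \ref{decomposition} with $c = \ui{AX - XB}/\ui{X}$ and with $E$ the union of the spectra of $A$ and $B$. Then
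\[
f(A) X - X f(B) = K_1(A,B)[X] + K_2(A,B)[AX - XB],
\]
and Lemma \ref{schur} gives
\begin{align*}
\ui{f(A) X - X f(B)} &\leq \left(f(c) - f(0) - c f'(c)\right) \ui{X} + f'(c) \ui{AX - XB} \\
&= \left(f(c) - f(0)\right) \ui{X}. \qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Corollary \ref{operators}]
Both sides are norm continuous in $A$ and $B$, so we may assume that the spectra are finite and that $c = \|AX - XB\| > 0$. The previous argument then bounds the left-hand side by
\[
\left(f(c) - f(0) - c f'(c)\right) \|X\| + c f'(c) \leq f(c). \qedhere
\]
\end{proof}

\begin{rem}\label{sharp_order}
The function $f(x) = \min(x,1) = \frac12 (x + 1 - |x-1|)$ is $1$-monotone and concave. An inequality $\|f(A) - f(B)\| \leq M f(\|A-B\|)$, with any constant $M$, would make $|x|$ operator Lipschitz on $[-1,1]$. This contradicts a theorem of Kato \cite{Kato}.
\end{rem}

\begin{rem}\label{majorization}
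Let $B = \diag(0,1)$ and $A = B + c\, u u^{T}$, where $u = (1,1)^T/\sqrt{2}$. As $c \to \infty$,
\[
v_1(A) - v_1(B) \to \diag(1,0) - \tfrac14 e e^{T}, \qquad e = (1,-1)^T/\sqrt{2}.
\]
The limit has trace norm $\sqrt{17}/4 > 1$, while $v_1(|A - B|)$ has trace norm at most $1$. So $\ui{f(A) - f(B)} \leq \ui{f(|A-B|)}$ fails for $f = v_1$.
\end{rem}

\section{Order two on general sets}

For $x_0 < x_1 < x_2 < x_3$ define the cross-ratio
\[
\crr(x_0,x_1,x_2,x_3) = \frac{(x_2 - x_0)(x_3 - x_1)}{(x_1 - x_0)(x_3 - x_2)}.
\]
It is invariant under M\"obius maps, and $|D_{x_0,x_3}(x_1,x_2)| = \log \crr(x_0,x_1,x_2,x_3)$. Condition (3) of Theorem \ref{schwarz} thus says that $f$ does not increase cross-ratios.

\begin{lem}\label{cross_ratio}
A strictly increasing function $f : F \to \R$ is $2$-monotone if and only if it does not increase cross-ratios.
\end{lem}
\begin{proof}
Fix $x_0 < x_1 < x_2 < x_3$ in $F$. Consider the symmetric form $\Lambda(q,\tilde{q}) = [x_0,x_1,x_2,x_3]_{f q \tilde{q}}$ on real polynomials of degree at most one. By Theorem \ref{fixed_order}, $f$ is $2$-monotone exactly when all these forms are positive.

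Write $q_i = \cdot - x_i$. For $i \neq j$, the number $\Lambda(q_i,q_j)$ is the divided difference of $f$ at the two remaining points, and so it is strictly positive. Since $q_1$ is a convex combination of $q_0$ and $q_2$, we have $\Lambda(q_1,q_1) > 0$. Hence $\Lambda$ is positive if and only if its determinant is non-negative. The bases $(q_3,q_0)$ and $(q_2,q_1)$ have the same orientation, so this determinant has the sign of
\[
[x_0,x_1]_f\, [x_2,x_3]_f - [x_0,x_2]_f\, [x_1,x_3]_f.
\]
This is non-negative exactly when $f$ does not increase the cross-ratio of the four points.
\end{proof}

On a general set the truncated quadratics acquire a gap. For $0 < s < t$ let
\[
v_{s,t}(x) =
\begin{cases}
(s + t) x - x^2 & \text{if } 0 \leq x \leq s, \\
st & \text{if } x \geq t.
\end{cases}
\]

\begin{lem}\label{gap}
There is a kernel $K \lhd v_{s,t}(x)/x$ on $(0,s] \cup [t,\infty)$ such that $(x-y) K(x,y) = v_{s,t}(x) - v_{s,t}(y)$.
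\end{lem}
\begin{proof}
By scaling we may assume $st = 1$. Put $\sigma = (s+t)/2 > 1$, $L = (0,s]$ and $R = [t,\infty)$. Let $\xi(x) = x$ on $L$ and $\xi(x) = 1/x$ on $R$, so that $0 < \xi \leq s < 1$. The function $\ell = v_{s,t}(x)/x$ equals $2\sigma - \xi$ on $L$ and $\xi$ on $R$. Abbreviate $\xi = \xi(x)$ and $\eta = \xi(y)$, and put
\[
J(x,y) = \xi\eta \left(\frac{2\sigma - \xi - \eta}{1 - \xi\eta} - \frac{1}{\sigma}\right)
= \xi\eta\, \frac{(\sigma - \xi)(\sigma - \eta) + \sigma^2 - 1}{\sigma (1 - \xi\eta)}.
\]
This is a product of positive kernels, and so it is positive. Define
\[
K = \frac{\ell^{\otimes 2} - \xi^{\otimes 2}}{2\sigma} - J^{\times}.
\]
Then $K = 2\sigma - x - y$ on $L \times L$ and $K = 0$ on $R \times R$. For $x \in R$ and $y \in L$,
\[
K(x,y) = \xi - \xi\eta\, \frac{2\sigma - \xi - \eta}{1 - \xi\eta} = \frac{\xi(1 - 2\sigma\eta + \eta^2)}{1 - \xi\eta} = \frac{(s-y)(t-y)}{x-y}.
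\]
So $K$ satisfies the required identity. By Lemma \ref{rules} (ii) and (v),
\[
K \lhd \frac{\ell^2 + \xi^2}{2\sigma} + J(x,x) = \ell - \xi + \frac{2\xi^2(\sigma - \xi)}{1 - \xi^2} = \ell - \frac{\xi(s - \xi)(t - \xi)}{1 - \xi^2} \leq \ell. \qedhere
\]
\end{proof}

\begin{lem}\label{relative}
Let $E = \{0 = t_0 < t_1 < \ldots < t_N\}$ and let $g : E \to \R$ be strictly increasing with $g(0) = 0$. Suppose that the second divided differences of $g$ are non-positive and the third are non-negative. If $A$ and $B$ are Hermitian with spectra in $E \setminus \{0\}$, then for all $X$ and every unitarily invariant norm,
\[
\ui{g(A)^{\frac12} X g(B)^{-\frac12} - g(A)^{-\frac12} X g(B)^{\frac12}} \leq \ui{A^{\frac12} X B^{-\frac12} - A^{-\frac12} X B^{\frac12}}.
\]
\end{lem}
\begin{proof}
Put $c_i = -[t_{i-1},t_i,t_{i+1}]_g$ for $1 \leq i < N$, and $c_N = 0$. By assumption $c_1 \geq c_2 \geq \ldots \geq c_N$. The function $v_{t_j,t_{j+1}}$ agrees with $(t_j + t_{j+1})x - x^2$ on $t_0,\ldots,t_{j+1}$ and is constant on $t_j,\ldots,t_N$. Its divided difference at $t_{i-1},t_i,t_{i+1}$ is therefore $-1$ for $i \leq j$ and $0$ for $i > j$. Comparing second divided differences, the values at $0$, and the slopes between the last two points, we get
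\[
g(x) = [t_{N-1},t_N]_g\, x + \sum_{j=1}^{N-1} (c_j - c_{j+1})\, v_{t_j,t_{j+1}}(x), \qquad x \in E.
\]
All coefficients are non-negative. By Lemma \ref{gap} there is a kernel $K \lhd g(x)/x$ on $E \setminus \{0\}$ with $(x-y) K(x,y) = g(x) - g(y)$. With $u = \sqrt{x/g(x)}$, the kernel $\tilde{K} = u^{\otimes 2} K$ satisfies $\tilde{K} \lhd 1$ and
\[
\tilde{K}(x,y) \left(\sqrt{\frac{x}{y}} - \sqrt{\frac{y}{x}}\right) = \sqrt{\frac{g(x)}{g(y)}} - \sqrt{\frac{g(y)}{g(x)}}.
\]
Now apply Lemma \ref{schur}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{schwarz}]
The equivalence of (1) and (3) is Lemma \ref{cross_ratio}, and (2) trivially implies (3).

Assume (3) and fix $a < b$ in $F$. The function
\[
g = \phi_{f(a),f(b)} \circ f \circ \phi_{a,b}^{-1}
\]
is strictly increasing on $\phi_{a,b}(F \cap [a,b)) \subset [0,\infty)$, vanishes at $0$, and does not increase cross-ratios. By Lemma \ref{cross_ratio} and Theorem \ref{fixed_order}, its third divided differences are non-negative. The cross-ratio inequality also holds with $x_3 = \infty$ and $g(\infty) = \infty$, which corresponds to the point $b$. In that case it reads $[x_0,x_2]_g \leq [x_0,x_1]_g$, so the second divided differences of $g$ are non-positive.

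Thus Lemma \ref{relative} applies to $A' = \phi_{a,b}(A)$, $B' = \phi_{a,b}(B)$ and $X = I$. Write $T = A'^{1/2} B'^{-1/2} = V|T|$ with $V$ unitary. Then
\[
A'^{\frac12} B'^{-\frac12} - A'^{-\frac12} B'^{\frac12} = V\left(|T| - |T|^{-1}\right) = 2 V \sinh\left(\tfrac12 D_{a,b}(A,B)\right).
\]
The same computation applies to $g(A') = \phi_{f(a),f(b)}(f(A))$ and $g(B')$. We conclude that, for every unitarily invariant norm,
\begin{equation}\label{sinh}
\ui{\sinh\left(\tfrac12 D_{f(a),f(b)}(f(A),f(B))\right)} \leq \ui{\sinh\left(\tfrac12 D_{a,b}(A,B)\right)}.
\end{equation}
For the operator norm this is (2).
\end{proof}

\begin{cor}
If $F$ is an interval and $f : F \to \R$ is strictly increasing and $2$-monotone, then the inequality in Theorem \ref{schwarz} (2) holds for every unitarily invariant norm.
\end{cor}
\begin{proof}
The quantity $\ui{D_{a,b}(A,B)}$ is a metric \cite[Section 6.4]{Bha2}. With $A'$ and $B'$ as above, define $A_0 = B, A_1, \ldots, A_N = A$ by
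\[
\phi_{a,b}(A_j) = B'^{\frac12} \left(B'^{-\frac12} A' B'^{-\frac12}\right)^{j/N} B'^{\frac12}.
\]
Each $D_{a,b}(A_{j+1},A_j)$ has the same eigenvalues as $D_{a,b}(A,B)/N$. The triangle inequality, the bound $|x| \leq 2|\sinh(x/2)|$ and \eqref{sinh} give
\[
\ui{D_{f(a),f(b)}(f(A),f(B))} \leq 2N \ui{\sinh\left(\tfrac{1}{2N} D_{a,b}(A,B)\right)}.
\]
Let $N \to \infty$.
\end{proof}

\end{document}
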